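# Analytic continuation of algebraicity in Berkovich geometry

Claude

*Autonomous unpublished manuscript*

This article concerns the fibres of a smooth proper morphism of Berkovich spaces, over a non-archimedean field of characteristic zero and arbitrary residue characteristic. We show that if the base is irreducible and the fibres over some non-empty open subset are Moishezon, then every fibre is Moishezon. In particular, a smooth limit of projective varieties is Moishezon. Algebraicity of the fibres therefore descends along flat morphisms, surjective or not. Algebraizability of the family itself does not descend, even along a finite covering by affinoid domains. This answers a question of Daylies.

## 1. Introduction

### 1.1. Motivation

Daylies [Day] developed faithfully flat descent for Berkovich spaces. He proved that a morphism between analytified schemes is algebraic as soon as it becomes so after a faithfully flat affinoid base change. He asked whether the same holds for objects, and proposed to begin with proper spaces. The basic problem behind this question is how far algebraicity over one part of the base controls the rest of the family.

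A smooth proper connected space of dimension $n$ is *Moishezon* if it has $n$ algebraically independent meromorphic functions. This is the natural form of algebraicity in families, since a limit of projective varieties need not be projective. Conrad's analogue [ConM] of a theorem of Artin, which we do not use, identifies Moishezon spaces with analytifications of proper algebraic spaces.

Over $\mathbb C$, Ehresmann's theorem and the exponential sequence show that the Moishezon property of a smooth family spreads from an open subset of the base to a dense Zariski open subset [RT], [Kol]. Whether it reaches the remaining fibres is the classical deformation limit problem. Popovici [Pop] and Barlet [Bar] studied it by means of Gauduchon metrics; see [Kol, §1] for a discussion.

The related non-archimedean results start from more structure. Conrad's theory of relative ampleness [Con] takes as given a line bundle on the total space. Maulik and Poonen [MP] study Néron–Severi groups in families that are already algebraic. The compactness theorems of Li [Li] and Yu [Yu] require positivity on the special fibre of a formal model, and Hartl and Lütkebohmert [HL] construct Picard varieties from a semistable model. We make no assumption on formal models. We know of no earlier continuation theorem for general smooth proper families.

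### 1.2. Our methods

The complex arguments do not carry over. The homotopy type of the fibres varies, there is no exponential sequence, and in positive residue characteristic no global semistable model is known to exist. We reduce to the case where the base is a curve, and move along an arc. The difficulty is to reach the endpoint $\xi$ of a half-open arc over which the fibres are Moishezon.

- We cover the family near $\xi$ by polystable charts, obtained from local alterations. They attach to each line bundle on a fibre a finite list of integers, its *type*, which is constant in connected families.

- The type controls the line bundle up to a twist by a local system. On a Moishezon fibre this twist is harmless. A maximum principle on dual graphs then bounds the degrees of the divisors of sections, uniformly, although some edges shrink to points as one approaches $\xi$.

- A normal family argument produces enough meromorphic functions on the limit fibre.

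The second step plays the role of Gauduchon metrics in [Pop] and [Bar]. It is also related to the estimates on dual complexes of Boucksom, Favre and Jonsson [BFJ]. The third step adapts Siegel's classical argument on meromorphic functions and Okounkov's counting of leading exponents.

### 1.3. Main results and overview of the article

Let $k$ be a complete, non-trivially valued, non-archimedean field of characteristic zero. Let $f:X\to S$ be a smooth proper morphism of strictly $k$-analytic spaces with geometrically connected fibres.

**Theorem 1.** *Suppose that $S$ is irreducible.*

1. *If the fibre of $f$ at one Abhyankar point is Moishezon, then every fibre is Moishezon.*
2. *If the fibre at one Abhyankar point is projective, then the fibre at every Abhyankar point is projective.*

Every non-empty analytic domain of $S$ contains Abhyankar points, so it is enough to test the hypothesis on an arbitrarily small open subset. Over a curve one can test it on rigid points.

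**Theorem 2.** *If $S$ is a compact irreducible curve, then either all fibres of $f$ are Moishezon or only countably many are. In particular, if $S$ is a disc and the fibres over the rigid points $s\ne0$ are projective, then $X_0$ is Moishezon.*

We then return to the question of Daylies.

**Theorem 3.**

1. *Suppose that $S=\mathcal M(\mathcal A)$ is irreducible, and let $\mathcal M(\mathcal B)\to S$ be flat with $\mathcal B\neq0$. If $X_{\mathcal B}$ is algebraizable, then every fibre of $X$ is Moishezon.*
2. *There are a smooth affinoid curve $\mathcal M(\mathcal A)$, a smooth proper $\mathcal A$-space $X$ and a faithfully flat morphism $\mathcal M(\mathcal B)\to\mathcal M(\mathcal A)$ such that $X_{\mathcal B}$ is projective over $\mathcal B$, while $X$ is not the analytification of any scheme locally of finite type over $\mathcal A$.*

Section 2 puts linear systems into families. Section 3 defines the type, Section 4 proves the main estimate, and Section 5 passes to the limit. Theorems 1 and 2 are proved in Section 6, and Theorem 3 in Section 7.

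### 1.4. Notation and technical reminders

**1.4.1. The general setting.** Analytic spaces are strict and Hausdorff, in the sense of [Ber93]. *Smooth* and *étale* mean quasi-smooth and quasi-étale [Duc], so boundaries are allowed. The fibres of $f$ have dimension $n\ge1$. A *geometric point* has values in a complete algebraically closed extension $K$ of $k$.

We write $\mathbb B^n_S(r)$ for the closed polydisc of radius $r$ over $S$, and $|z|=\max|z_i|$ for a tuple $z$. We fix $\varpi\in k$ with $0<|\varpi|<1$. We use freely GAGA over affinoid algebras, Kiehl's finiteness theorem, and its consequences: closedness of proper images, semicontinuity and generic base change.

In Sections 2 to 5, $k$ is algebraically closed and spherically complete, with $|k^\times|=\mathbb R_{>0}$. We fix a homomorphism $\alpha\mapsto\langle\alpha\rangle$ from $\mathbb R$ to $k^\times$ with $\log|\langle\alpha\rangle|=\alpha$.

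**1.4.2. Abhyankar points and branches.** A point $s$ of an irreducible space $S$ is *Abhyankar* if the residual transcendence degree and the rational rank of $\mathcal H(s)/k$ add up to $\dim S$. Such a point lies in no proper Zariski closed subset.

Over the field of Sections 2 to 5, every point of a smooth curve is rigid or of type 2. The branches at a point of type 2 are the rank two points of the associated adic space that specialize it.

**1.4.3. Frames.** Let $Y$ be smooth, proper and connected of dimension $n$ over $K$. A *frame* is a line bundle $L$ with sections $\sigma_0,\dots,\sigma_r$ such that the induced meromorphic map to $\mathbb P^r$ has generic rank $n$. It is *mobile* if its base locus has codimension at least two. Removing the fixed divisor makes any frame mobile.

By GAGA and generic smoothness, the rank condition says that $n$ of the ratios $\sigma_i/\sigma_j$ are algebraically independent. Thus $Y$ is Moishezon if and only if it has a frame, and then
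$$h^0(Y,L^N)\ge\binom{N+n}{n}.\tag{1}$$
A *family of frames* over an $S$-space $H$ is a line bundle with sections on $X_H$ that induces a frame on every geometric fibre.

**1.4.4. Étale coordinates.** Let $S$ be affinoid, and let $U$ be an affinoid space étale over $\mathbb A^d_S$. Then $U$ has a presentation with invertible Jacobian. A small perturbation of its equations gives an isomorphic space, by an isomorphism close to the identity [Hub, §1.7]. Hence the equations may be taken polynomial over $\mathcal O(S)$. If $S$ is a disc centred at $0$, then $U\simeq U_0\times S$ after shrinking $S$.

**1.4.5. Alterations.** We use resolution of singularities for affinoid spaces in characteristic zero [Tem08], and the following three results.

**(A1)** If $T_0$ is integral, separated, flat and of finite type over $\mathbb Z$, and $Z\subsetneq T_0$ is closed, there is a regular alteration of $T_0$ on which the preimage of $Z$ is a strict normal crossings divisor [dJ, Theorem 8.2].

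**(A2)** Let $P\to T_0$ be projective and dominant, with $P$ integral and with geometrically irreducible generic fibre. There are projective alterations $P'\to P$ and $T\to T_0$ with regular sources such that $P'\to T$ is log smooth for a strict normal crossings divisor of $T$ and its preimage [IT, Theorem 3.5], [Tem17b, Theorem 4.3.1]. After projective toroidal modifications, and extraction of roots of the boundary equations of $T$, this morphism becomes semistable [ALT, Theorem 2.7 and §4]. This means that $P'$ is locally smooth over
$$T[x_{ij}]/(x_{i0}\cdots x_{id_i}-q_i)_i,$$
where the $q_i$ are equations of boundary components of $T$.

**(A3)** Over an algebraically closed field, a compact smooth space has a finite étale covering by affinoid spaces with strictly semistable affine formal models [Tem17a, Theorem 3.4.1].

**1.4.6. Class groups.** The divisor class group of a log regular local ring [Kat] is isomorphic, by the natural map, to that of its monoid. This theorem is due to Gabber and Ramero; see [Ish, Main Theorem B]. In particular, the class group is generated by the boundary divisors. Moreover, the locus where a rank one reflexive sheaf on a log regular scheme fails to be invertible is locally a union of log strata.

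## 2. Families of frames

In the first two lemmas, $Y$ is as in 1.4.3 and $L$ carries a frame.

**2.1. Lemma.** *For every line bundle $M$ on $Y$, there is $N\ge1$ with $H^0(Y,L^N\otimes M)\ne0$.*

*Proof.* Choose $n+1$ sections that form a frame, and let $b:Y'\to Y$ be the blow-up of their base ideal. We obtain a generically finite proper surjection $g:Y'\to\mathbb P^n$ with $g^*\mathcal O(1)\subset b^*L$. The coherent sheaf $g_*b^*M$ is non-zero, so its high twists have sections. Since $b_*\mathcal O_{Y'}=\mathcal O_Y$, these give sections of $L^N\otimes M$. ∎

A class in $H^1(|Y|,\mathbb R)$ defines, through $\alpha\mapsto\langle\alpha\rangle$, a line bundle with locally constant transition functions. We call such a line bundle *topological*.

**2.2. Lemma.** *If $M$ is topological, there is $N\ge1$ such that $H^0(Y,L^N\otimes M^j)\ne0$ for all $j\in\mathbb Z$.*

*Proof.* As $|Y|$ is compact, $H^1(|Y|,\mathbb R)=H^1(|Y|,\mathbb Z)\otimes\mathbb R$. Write the class of $M$ as a real combination of integral classes $c_1,\dots,c_l$. The cocycles $\prod\lambda_i^{c_i}$ define a family $M_\lambda$ over $(\mathbb G_{m,K}^l)^{\rm an}$ that contains all powers of $M$.

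Apply Lemma 2.1 at a geometric point over the Gauss point. For the resulting $N$, the locus where $L^N\otimes M_\lambda$ has a non-zero section is Zariski closed and contains the Gauss point. It is therefore the whole torus. ∎

**2.3. Proposition.** *Suppose that $S$ is affinoid and that $X_t$ is Moishezon for a geometric point $t\in S(K)$. Let $\zeta\in S^{\rm ad}$ be a specialization of the point underlying $t$. There is a smooth connected affinoid space $H$ over $S$, with a family of frames, such that $\zeta$ is in the image of $H^{\rm ad}$. If $X_t$ is projective, the frames can be taken to be closed immersions.*

*Proof.* Choose a valuation ring $O$ of $K$, with $K^{\circ\circ}\subset O\subset K^\circ$, that induces $\zeta$. Put $R=\mathcal O^\circ(S)$ and choose a formal model $\mathfrak X$ of $X$ over $R$. It is proper [Tem00].

Let $D$ be the divisor of a non-zero section belonging to a frame on $X_t$; in the projective case take it very ample. Its schematic closure in $\mathfrak X_O$ is torsion-free over $O$. It is therefore flat, and topologically of finite presentation [FGK].

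The Hilbert functors of the schemes $\mathfrak X/\varpi^m$ over $R/\varpi^m$ are algebraic spaces locally of finite presentation [Art]. Each is a nilpotent thickening of the preceding one, so an affine étale chart of the first lifts uniquely to all of them. In the limit we obtain an affine formal scheme $\mathfrak H$, topologically of finite presentation over $R$, with a flat family of closed formal subschemes. Since $O$ is strictly henselian, we may choose the chart so that the closure of $D$ comes from an $O$-point of $\mathfrak H$.

Let $h$ be the resulting point of $\mathfrak H_\eta$, let $H_1$ be its reduced Zariski closure, and let $\mathcal I$ be the ideal of the family on $X_{H_1}$. The following conditions hold outside a proper Zariski closed subset of $H_1$:

- $H_1$ is smooth, and $\mathcal I$ is invertible;
- the formation of $f_*\mathcal I^\vee$ commutes with base change;
- a fixed set of generators of $f_*\mathcal I^\vee$ is a frame on each fibre, and a closed immersion in the projective case.

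Choose a non-zero function $g$ vanishing on this closed subset. Then $g(h)\ne0$. Take for $H$ the connected component of $\{|g|\ge|g(h)|/2\}$ that contains $h$. ∎

**2.4. Remarks.** (a) This proof works over any complete algebraically closed field. Take $S$ to be a point and consider a rigid point of $H$. It follows that being Moishezon, or projective, is insensitive to extension of algebraically closed ground fields. We may therefore speak of a Moishezon or projective fibre without specifying a geometric point.

(b) Suppose that $S$ is a smooth curve and that $\zeta$ is a branch. Then $H\to S$ is non-constant, hence flat. Its image on adic spaces is open [BL, Corollary 5.11], so it contains a closed initial segment of the branch. The fibre over a type 2 point of the image has dimension $\dim H-1$, and so contains an Abhyankar point of $H$.

**2.5. Proposition.** *Let $H$ be a smooth connected affinoid space over $S$ with a family of frames. Let $(L,\sigma_i)$ be a mobile frame on a geometric fibre above the image of an Abhyankar point of $H$. After extension of its field, this frame belongs to a family of mobile frames over a connected $H$-space $Q$ whose image contains all Abhyankar points of $H$. If it is a closed immersion, all members of the family can be taken to be closed immersions.*

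*Proof.* Let $A$ be the given line bundle on $X_H$. After extending the field, our fibre is $X_h$, where $h\in H(K)$ lies over an Abhyankar point. Lemma 2.1 gives a non-zero section $\epsilon$ of $A_h^N\otimes L^{-1}$ for some $N$.

By generic base change, there are sections of $A^N$ on $X_H$ that restrict to a basis of $H^0(X_h,A_h^N)$. The coordinates of the tuple $(\epsilon\sigma_i)$ in this basis define a $K$-point $q$ of a projective space over $H$. Over that projective space we have tautological sections $\tilde\sigma_i$ of $A^N\otimes\mathcal O(1)$. Let $\overline Q$ be the reduced Zariski closure of $q$. By GAGA, it is the analytification of an integral projective scheme dominating $\operatorname{Spec}\mathcal O(H)$.

Let $\mathcal I$ be the base ideal of the $\tilde\sigma_i$ on $X_{\overline Q}$. Over the smooth locus of $\overline Q$ we have $\mathcal I^{\vee\vee}=\mathcal O(-\Delta)$ for a divisor $\Delta$, and the support of $\mathcal I^{\vee\vee}/\mathcal I$ has codimension at least two. Remove from $\overline Q$ its singular locus, the locus where this support has a fibre of codimension at most one, and the locus where the $\tilde\sigma_i$ are not a frame. Their union is a proper Zariski closed subset, so it is algebraic and does not contain $q$.

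Its complement $Q$ is connected and has a point over every Abhyankar point of $H$. On $X_Q$, the line bundle $A^N\otimes\mathcal O(1)(-\Delta)$ carries a family of mobile frames. Since $(L,\sigma_i)$ is mobile, $\Delta_q=\operatorname{div}\epsilon$, and the member at $q$ is the given frame.

For the last assertion, also remove the locus where the support of $\mathcal I^{\vee\vee}/\mathcal I$ has non-empty fibre, and the locus where the map from the blow-up of $\mathcal I$ to projective space is not a closed immersion. These are Zariski closed in $\overline Q$ and avoid $q$. ∎

## 3. Polystable charts and the type of a line bundle

### Charts over a germ

A *germ* is a smooth connected affinoid curve $S$ together with $\zeta$, which is either a rigid point or a branch at a point of type 2. We write $\xi$ for the rigid point, or for the origin of the branch. Put $R=\mathcal O^\circ(S)$. Let $\bar\zeta$ be the reduction of $\zeta$, a closed point, and let $\Omega\subset S$ be its formal fibre. The set $\Omega$ is open and connected. It contains $\xi$ in the first case, and an open initial segment of the branch in the second.

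To *localize* at a rigid point is to replace $S$ by a small closed disc around it. To localize at a branch is to replace $(S,\zeta)$ by a germ $(S',\zeta')$ with a morphism $S'\to S$ sending $\zeta'$ to $\zeta$. In the second case we may thus pass to finite covers and avoid finitely many rigid points.

**3.1. Definition.** A formal $R$-scheme $\mathfrak W$ is *polystable* if, Zariski locally, it has a smooth morphism to
$$\operatorname{Spf}R\langle x_{ij}\rangle/(x_{i0}\cdots x_{id_i}-q_i)_i,$$
where the $q_i\in R$ are invertible on $S$. We write $W$ for its generic fibre and $\overline W$ for its fibre over $\bar\zeta$.

We call $\mathfrak W$, or $W$, a *chart* if it is affine and such a morphism exists globally, with the following properties. All $d_i$ are positive, all $q_i$ vanish at $\bar\zeta$, and the locus $\{x_{ij}=0\text{ for all }i\text{ and all }j\in J_i\}\subset\overline W$ is non-empty and irreducible for every choice of non-empty sets $J_i$.

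For any polystable $\mathfrak W$, open subschemes that are charts cover $\overline W$. At a given point, one discards the coordinates that do not vanish and the components of closed strata that miss the point. In a chart, the closure of every stratum contains the minimal stratum.

Let $t\in\Omega(K)$. The special fibre of $\mathfrak W_t$ is the scalar extension of $\overline W$. Each irreducible component $Y_v$ is smooth and defines a point $v\in W_t$, a *vertex*. Each closed stratum $E_e$ of codimension one defines an *edge* $e\subset W_t$ between two vertices. Its length is $\ell_e(t)=-\log|q_i(t)|$ for some $i$. The function $\ell_e$ is continuous and bounded on $S$, and positive on $\Omega$, but it may vanish at $\xi$.

We use the following standard facts (see [Ber99, §5] and [Ber04, §5]). Here $g$ is a non-zero function on the fibre $W_t$ of a chart, and $\bar g_v$ is its reduction on $Y_v$ after rescaling.

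**(P1)** The Shilov boundary of the generic fibre of an affine open subscheme of $\mathfrak W_t$ consists of its vertices.

**(P2)** The function $\log|g|$ is convex and piecewise affine, with integral slopes, on the skeleton, which is a product of simplices. Its outgoing slope at $v$ along $e$ is $-\operatorname{ord}_{E_e}\bar g_v$.

**(P3)** Let $D_v\ge0$ be the part of $\operatorname{div}\bar g_v$ that does not involve the $E_e$. Let $\kappa_e\ge0$ be the total increase of the slope of $\log|g|$ along $e$. The reduction of the cycle $\operatorname{div}g$ is $\sum_vD_v+\sum_e\kappa_eE_e$.

To check (P3) at a prime divisor of the special fibre, lift étale coordinates of that divisor and pass to the fibre over their Gauss point. The statement becomes the usual count of zeros in a disc or an annulus.

**3.2. Proposition.** *Let $U$ be affinoid and étale over $\mathbb A^d_S$, and let $\mathfrak U$ be a formal model of $U$. After localizing, there is a proper morphism $\mathfrak W\to\mathfrak U$ with $\mathfrak W$ polystable and $\overline W$ quasi-projective, such that every $W_t\to U_t$ is surjective and is étale on a dense Zariski open subset.*

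*Proof.* Suppose first that $\zeta$ is a branch. By 1.4.4, $U$ is the generic fibre of the completion of an affine $R$-scheme $\mathcal U$ of finite presentation. We may assume that $\mathfrak U$ is obtained by blowing up a finitely generated ideal containing a power of $\varpi$. Embed $\mathcal U$ as an open subscheme of a projective $R$-scheme of finite presentation.

After a finite cover of $S$, the components of the fibre over $\operatorname{Frac}R$ are geometrically irreducible. Descend these data to a finitely generated subring $R_0\subset R$. Apply (A2) to the closure of each component, after blowing up the ideal.

The resulting base $T\to\operatorname{Spec}R_0$ is obtained by an alteration and extraction of roots. After localizing, $\operatorname{Spec}R\to\operatorname{Spec}R_0$ therefore lifts to $T$. The lift sends the generic point to the generic point. Pull back the semistable families, take the preimage of $\mathcal U$, and complete. Outside finitely many rigid points of $S$, the $q_i$ are invertible and the maps on fibres are surjective and generically étale. We localize once more to avoid those points.

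The same proof works over $\mathcal M(k)$ in place of $S$, with no localization.

Suppose now that $\zeta$ is the centre of a disc. By 1.4.4, $U\simeq U_0\times S$ after shrinking. Shrinking further, the generators of the ideal to be blown up are constant in the direction of $S$ modulo any prescribed power of $\varpi$. Apply the result over $\mathcal M(k)$ to $U_0$ and take the product with $S$. ∎

### Gauges

**3.3. Definition.** Let $\mathfrak W$ be a chart and let $t\in\Omega(K)$. A *gauge* on a line bundle $L$ over $W_t$ is the metric defined by a line bundle on $\mathfrak W_t$ that extends $L$.

A morphism between fibres of charts extends to their affine models, since these have reduced special fibres. Thus gauges pull back to gauges.

**3.4. Lemma.** *If $h,h'$ are gauges on $L$, then*
$$\log(h/h')=c+\sum_{i}\sum_{j\ge1}\mu_{ij}\log|x_{ij}|,\qquad c\in\mathbb R,\quad \mu_{ij}\in\mathbb Z.\tag{2}$$
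*Let $B$ be an analytic space over $\Omega$. If a continuous function on $W_B$ has the form (2) on every geometric fibre, then its* slopes *$\mu_{ij}$ are locally constant on $B$.*

*Proof.* Locally on $\mathfrak W_t$, we have $h/h'=|g|$ for a unit $g$ on the generic fibre. Take an open subscheme that meets the minimal stratum; it contains all vertices. By (P2) for $g$ and $g^{-1}$, the function $\log|g|$ is affine on the skeleton. This gives (2) at the vertices. The difference between the two sides of (2) is locally the logarithm of the absolute value of a unit, so it vanishes everywhere by (P1).

For the second assertion, consider the smooth open part of the model belonging to a vertex. The function is constant on its fibres over $B$, so its value at that vertex varies continuously on $B$. Each $\mu_{ij}$ is a difference of two such values divided by a positive continuous length. It is a continuous function with integer values. ∎

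**3.5. Lemma.** *Let $\mathfrak W$ be a chart, let $B$ be an affinoid space over an algebraically closed extension of $k$ with a morphism to $\Omega$, and let $L$ be a line bundle on $W_B$. There are finitely many reduced connected affinoid spaces $B'\to B$, jointly surjective, such that $L$ extends to a line bundle on each $\mathfrak W\widehat\otimes_R\mathcal O^\circ(B')$. In particular, gauges exist.*

*Proof.* We may assume that $B$ is integral. Put $R'=\mathcal O^\circ(B)$. Since smooth algebras lift, $\mathfrak W\widehat\otimes R'$ is the completion of an algebra $P$ that is smooth over $R'[x]/(x_{i0}\cdots x_{id_i}-q_i)$.

After inverting $\varpi$, the henselization and the completion of $P$ along $\varpi$ have the same isomorphism classes of finite projective modules [GR, Corollary 5.4.42]. Replacing $P$ by an étale algebra with the same completion, we may assume that $L$ comes from $P[1/\varpi]$. Descend $P$ and $L$ to an algebra $P_1$ over a finitely generated subring $R_1\subset R'$ in which each $q_i$ divides a power of $\varpi$.

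By (A1), choose a regular alteration $T\to\operatorname{Spec}R_1$ on which $\{\varpi=0\}$ has strict normal crossings. By the valuative criterion, finitely many affinoid spaces $B'$ equipped with lifts $\operatorname{Spec}\mathcal O^\circ(B')\to T$ cover $B$. The scheme $Z=\operatorname{Spec}P_1\times_{R_1}T$ is log smooth over $T$, hence log regular [Kat, Theorem 8.2]. Its boundary is $\{\varpi=0\}$.

The special fibre of $\mathfrak W\widehat\otimes\mathcal O^\circ(B')$ is $\overline W\times\overline{B'}$, and it maps to $Z$. Fix a closed point $w_0$ of the minimal stratum and a point $b_0\in\overline{B'}$. By 1.4.6, $L$ has a reflexive extension to $Z$ that is invertible at the image of $(w_0,b_0)$.

The locus where this extension is not invertible meets each $\overline W\times\{b\}$ in a closed union of strata. That intersection is either empty or contains $(w_0,b)$. It is therefore empty for all $b$ in a neighbourhood of $b_0$. Over this neighbourhood, the extension pulls back to the required line bundle. Finitely many such neighbourhoods cover $\overline{B'}$. ∎

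### Atlases and types

**3.6. Definition.** An *atlas* of $X$ over a germ consists of the following finite data.

(a) Affinoid domains $U_j\subset X$, finite flat maps $\pi_j:U_j\to\mathbb B^n_S(1)$, and radii $0<r'<r<1$, such that the sets $V'_j=\{|\pi_j|\le r'\}$ cover $X$. We put $V_j=\{|\pi_j|\le r\}$.

(b) Maps $p_j:W_j\to U_j$ as in Proposition 3.2. We require that $\pi_j$ extend to $\mathfrak W_j$, and that the ideal generated by its coordinates and a scalar of absolute value $r$ be invertible. We also require that each $p_j^{-1}(V_i\cap V_j)$ be the generic fibre of an open formal subscheme. We fix a projective embedding of $\overline W_j$ and a covering of it by charts.

(c) A family of charts $(W_a\to X)_{a\in A}$ containing those of (b), and a subset $A_0\subset A$ whose charts cover $X_\Omega$.

(d) For $a\in A_0$ and $a'\in A$, charts mapping to $W_a\times_XW_{a'}$ that cover it over $\Omega$. We call them *overlap charts*.

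**3.7. Proposition.** *After localizing, $X$ has an atlas.*

*Proof.* Let $x\in X_\xi$. Since $f$ is smooth and has no boundary, $x$ has an affinoid neighbourhood $U$ with étale coordinates and a closed immersion $g:U\to\mathbb B^l_S(1)$ such that $|g(x)|<1$. Choose a tuple $z$ of $n$ linear forms in $g$, with coefficients in $k^\circ$, whose reductions have finitely many common zeros on the reduction of $U_\xi$.

Fix $\rho$ with $|g(x)|<\rho<1$. In the compact set $U_\xi\cap\{|z|\le\rho\}$, the subset $\{|g|<1\}$ is one of finitely many formal fibres. It is therefore compact, and $|g|<\rho_1$ on it for some $\rho_1<1$. After shrinking $S$ around $\xi$, the set $\{|z|\le\rho,\ |g|=\rho_1\}$ is empty. Then
$$z:\{|z|\le\rho,\ |g|\le\rho_1\}\longrightarrow\mathbb B^n_S(\rho)$$
is a morphism of affinoid spaces without boundary, hence finite. It is flat because its source and target are smooth of the same dimension. Rescaling $z$ and using the properness of $f$, we obtain (a). Proposition 3.2, applied to suitable models, gives (b).

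Suppose that $\zeta$ is a branch. Take $A=A_0$ to consist of the charts of (b). Resolve the singularities of each reduced space underlying $W_a\times_XW_{a'}$. The resolution is smooth over $S$ outside finitely many rigid points, which we avoid. Cover it by affinoid spaces with étale coordinates and apply Proposition 3.2 to obtain (d).

Suppose that $\zeta$ is rigid. We may assume that $U_j\simeq U_{j,\xi}\times S$. Apply (A3) to the $U_{j,\xi}$ and take products with $S$. This gives charts that are étale over $X$ and cover it, and we take them as $A_0$. Each $W_a\times_XW_{a'}$ is now étale over $W_{a'}$, hence smooth over $S$. Proposition 3.2 again gives (d). ∎

We fix an atlas. For each edge $e$ of each $\mathfrak W_j$, we also fix a chart $a(e)$ from (b) that contains the generic point of $E_e$.

Let $L$ be a line bundle on $X_t$, with $t\in\Omega(K)$. A *gauge system* is a choice of a gauge $h_a$ for $L$ on each $W_{a,t}$. Let $Y_v$ be a projective component of some $\overline W_j$. Above its open stratum, the gauges from (b) agree up to constants. After rescaling, their reductions glue to a line bundle on that stratum. Extend it across the generic point of each $E_e\subset Y_v$ by means of $h_{a(e)}$. Since $Y_v$ is smooth, this determines a line bundle $\overline L_v$ on $Y_v$. Let $d_v$ be its degree for the fixed projective embedding.

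**3.8. Definition.** The *type* of the gauge system is the list of the integers $d_v$ and of the slopes of $\log(h_a/h_{a'})$ on all overlap charts. We say that $L$ *admits the type* $\tau$ if it has a gauge system of type $\tau$.

**3.9. Proposition.** *Let $B$ be a connected analytic space over $\Omega$, and let $L$ be a line bundle on $X_B$. The set of types admitted by $L_b$ is independent of the geometric point $b$ of $B$.*

*Proof.* We may assume that $B$ is affinoid. It suffices to treat each member of a finite surjective family of connected affinoid spaces $B'\to B$, since their images form a finite closed covering of $B$. By Lemma 3.5, we may thus assume that $L$ has a formal model over $\mathcal O^\circ(B)$ on every chart $a\in A$. These models give a gauge system on each fibre. Its slopes are constant by Lemma 3.4.

Consider a projective component $Y_v$ and two of the models above its open stratum. The ratio of their metrics is constant on each fibre over $B$. Evaluate it along a section of this smooth formal scheme. Locally on $\overline B$, it is then the absolute value of a unit of $\mathcal O(B)$. After rescaling by such units the metrics agree. So do the models, because the special fibre is reduced.

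Locally on $\overline B$, the $\overline L_v$ are therefore the fibres of one line bundle on $Y'_v\times\overline B$, where $Y_v\setminus Y'_v$ has codimension at least two. Restricting to a complete intersection curve in $Y'_v$ shows that $d_v$ is constant.

Finally, by Lemma 3.4, any gauge system on one fibre differs from ours by constants and monomials. Constants do not change the type, and we can multiply the models by the same monomials over all of $B$. ∎

## 4. A uniform bound for divisors

We keep the germ and the atlas. Let $D$ be an effective divisor on $X_t$. The push-forward $\pi_{j*}D$ has an equation on $\mathbb B^n_K(r)$. Let $\delta_j(D)$ be the degree of the reduction of this equation, after rescaling the coordinates and the equation. The function $\delta_j$ is additive and non-negative.

**4.1. Theorem.** *For each type $\tau$ there is a constant $C$ with the following property. Let $t$ be a geometric point of $\Omega$ sufficiently near $\xi$. Let $L$ be a line bundle on $X_t$ that carries a frame and admits the type $\tau$. Then*
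$$\delta_j(\operatorname{div}\sigma)\le CN$$
*for all $j$, all $N\ge1$ and all non-zero $\sigma\in H^0(X_t,L^N)$.*

In the rest of this section, constants depend only on the atlas and on $\tau$. The proof needs two lemmas.

**4.2. Lemma.** *If $L$ admits the type $\tau$, there is a topological line bundle $M$ on $X_t$ such that $L\otimes M$ has a gauge system $(h'_a)$ of type $\tau$ with*
$$|\log(h'_a/h'_{a'})|\le C\quad\text{on }(W_a\times_XW_{a'})_t,\qquad a\in A_0,\ a'\in A.$$

*Proof.* Let $(h_a)$ have type $\tau$, and put $\lambda_{aa'}=\log(h_a/h_{a'})$. On an overlap chart we have $|q_i|\le|x_{ij}|\le1$, and $|q_i|$ is bounded below on $S$. By (2), the oscillation of $\lambda_{aa'}$ on that chart is bounded. The fibres of the overlap charts are compact and connected. Hence $(W_a\times_XW_{a'})_t$ has a bounded number of connected components, and on each of them $\lambda_{aa'}$ is within a bounded distance of a constant.

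These constants satisfy, up to a bounded error, the equations
$$c_{a_1a_2}+c_{a_2a_3}=c_{a_1a_3}\qquad(a_1,a_2\in A_0,\ a_3\in A)\tag{3}$$
imposed by the points of the triple fibre products. The number of unknowns is bounded, so only finitely many linear systems occur as $t$ varies. Thus there is an exact locally constant solution $c$ of (3) with $|\lambda-c|\le C$.

We show that $c$ defines a local system on $|X_t|$. Put $W=\coprod_{a\in A_0}W_{a,t}$. For $x\in X_t$, choose a rigid point $w_0$ of the fibre $W_x$. The map $W_x\times_xw_0\to W_x$ is finite étale. Averaging $c(\cdot,w_0)$ over its geometric fibres gives a locally constant function $b$ on $W_x$ with $c(w,w')=b(w)-b(w')$. By compactness, $b$ extends to a locally constant function $b_O$ over an open neighbourhood $O$ of $x$, and the identity holds over $O$.

For $a'\notin A_0$, equation (3) shows that $b_O(w)-c(w,w')$ descends to a locally constant function of $w'\in W_{a',t}$ over $O$. We call it $b_O$ too. The differences $b_O-b_{O'}$ descend to locally constant functions on $O\cap O'$.

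Let $M$ be the topological line bundle with local generators $m_O$ and relations $m_{O'}=\langle b_O-b_{O'}\rangle m_O$. The sections $\langle b_O\rangle m_O$ glue to a generator $m_a$ on each $W_{a,t}$. The ratios $m_a/m_{a'}$ are locally constant, and equal $\langle c_{aa'}\rangle$ for $a\in A_0$. Define $h'_a(\sigma\otimes m_a)=h_a(\sigma)$. The type is unchanged, and $\log(h'_a/h'_{a'})=\lambda_{aa'}-c_{aa'}$. ∎

Consider a finite graph with integral weights $w_e\ge1$ and lengths $\ell_e>0$. For a function $g$ that is affine on the edges, put
$$\Delta g(v)=\sum_{e=vv'}w_e\,\frac{g(v')-g(v)}{\ell_e}.$$
An *exit edge* of a set of vertices is an edge with exactly one end in the set. In the next lemma, the other edges may be arbitrarily short.

**4.3. Lemma.** *Let $I$ be a connected set of vertices with at least one exit edge. Suppose that all lengths are at most $C_0$, and that the exit edges have length at least $1/C_0$. There are $\varepsilon,C>0$, depending only on $C_0$ and the weighted graph, with the following property. For every $y\in I$ there is a function $g$, zero at the vertices outside $I$, such that*
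$$\varepsilon\le g\le C\ \text{ on }I,\qquad|g'|\le C,\qquad\Delta g(y)=-1,\qquad\Delta g\ge\varepsilon\ \text{ on }I\setminus\{y\}.$$

*Proof.* Let $g_y$ be the Green function. It vanishes outside $I$, is harmonic on $I\setminus\{y\}$, and satisfies $\Delta g_y(y)=-1$. It is positive on $I$ and maximal at $y$.

For $0\le\alpha<g_y(y)$, sum $\Delta g_y$ over $\{g_y>\alpha\}$. This shows that the numbers $w_e|g'_y|$, for the edges leaving that set, add up to $1$. Hence $|g_y'|\le1$ and $g_y\le\sum\ell_e$. Taking $\alpha=0$ and using the lower bound on the exit edges, we also obtain a positive lower bound for $g_y(y)$.

Now let $\alpha<g_y(y)$ be a value of $g_y$ on $I$, and sum $\Delta g_y$ over $J=\{v\in I:g_y(v)\le\alpha\}$. The current entering $J$ from $I\setminus J$ equals the current leaving $J$ through exit edges of $I$, which is at most $C\alpha$. Some edge joins $J$ to $I\setminus J$, so the next larger value of $g_y$ is at most $C'\alpha$. Thus $g_y$ has a uniform positive lower bound on $I$.

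Take $g=g_y-\varepsilon\sum_{y'\in I\setminus\{y\}}g_{y'}$ with $\varepsilon$ small. ∎

*Proof of Theorem 4.1.*

*Step 1: removing the twist.* Let $M$ be given by Lemma 4.2. It suffices to prove the bound for sections of powers of $L'=L\otimes M$. Indeed, Lemma 2.2 gives $N_0$ and a non-zero section $\sigma'$ of $L^{N_0}\otimes M^{2N_0}$. If $\sigma$ is a section of $L^N$, then $\sigma^{N_0}\sigma'^N$ is a section of $L'^{\,2NN_0}$. Hence
$$N_0\,\delta_j(\operatorname{div}\sigma)\le2CNN_0,$$
and $N_0$, which may depend on $t$, cancels.

So let $\sigma$ be a non-zero section of $L'^N$. For $x\in X_t$, let $\phi(x)$ be the supremum of $\log|\sigma|_{h'_a}(w)$ over all $a\in A_0$ and all $w\in W_{a,t}$ above $x$. By Lemma 4.2,
$$\phi=\log|\sigma|_{h'_a}+O(N)\quad\text{on }W_{a,t},\qquad a\in A.\tag{4}$$
Put $\Phi=\sup\phi$, which is finite.

*Step 2: the graphs.* Fix $j$. Call a vertex of $\mathfrak W_j$ *inner* if it is joined to a vertex above $V_j$ by a path, possibly trivial, of edges with $\ell_e(\xi)=0$.

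If $v$ is inner, then $Y_v$ is projective. Indeed, put $\theta=\max(|\pi_j|,r)$. By 3.6(b), $\theta$ is a ratio of gauges on the trivial line bundle. By Lemma 3.4, the slopes of $\log\theta$ do not depend on $t\in\Omega$. Therefore $\theta(v)\to r$ as $t\to\xi$. So $Y_v$ lies in the fibre over the origin of the proper map $\overline W_j\to\mathbb A^n$.

Let $I$ be a connected component of the set of inner vertices. It has an exit edge, because each connected component of $W_{j,t}$ maps onto the unit polydisc. Its exit edges satisfy $\ell_e(\xi)>0$. Give each edge meeting $I$ the weight $w_e=\deg E_e$. Lemma 4.3 now applies, uniformly for $t$ near $\xi$.

*Step 3: Green's formula.* Let $\phi_e$ be the convex function $\log|\sigma|_{h'_{a(e)}}$ on the edge $e$. Define $D_v$ and $\kappa_e$ from $\sigma$ as in (P3). For $v\in I$, the reduction of $\sigma$ is a rational section of $\overline{L'}_v^{\,N}$. By (P2),
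$$Nd_v=\deg D_v-\sum_{e\ni v}w_e\,\partial_e\phi_e(v),$$
where $\partial_e$ denotes the outgoing slope.

Fix $y\in I$ and let $g$ be the function of Lemma 4.3. Multiply by $g(v)$, sum over $v$, and integrate by parts on each edge, oriented from $v$ to $v'$. We obtain
$$N\sum_vg(v)d_v=\sum_vg(v)\deg D_v+\sum_ew_e\int_eg\,d\phi'_e+\sum_ew_eg'_e\bigl(\phi_e(v')-\phi_e(v)\bigr).$$
The slopes of $g$ are bounded. By (4), the last sum is therefore $-\sum_v\phi(v)\Delta g(v)+O(N)$. Since $\sum_v\Delta g(v)=0$, this gives
$$\sum_vg(v)\deg D_v+\sum_ew_e\int_eg\,d\phi'_e+\sum_v\bigl(\Phi-\phi(v)\bigr)\Delta g(v)=O(N).$$
Every term on the left is non-negative, except the term of the last sum with $v=y$. Consequently
$$\sum_{v\in I}\deg D_v+\sum_{e\subset I}\kappa_e+\sum_{v\in I}\bigl(\Phi-\phi(v)\bigr)\le C\bigl(N+\Phi-\phi(y)\bigr),\tag{5}$$
where $e\subset I$ means that both ends of $e$ are in $I$.

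*Step 4: propagation.* Let $Z$ be a connected component of $V_{j,t}$, and let $x\in Z$. Each connected component $Z'$ of $p_j^{-1}(Z)$ maps onto $Z$, since $p_j$ is proper and generically étale. Lift $x$ to $Z'$. By (P1) and (4), some vertex $y$ of $Z'$ satisfies $\phi(y)\ge\phi(x)-CN$. All vertices of $Z'$ belong to the same set $I$. Hence (5) gives
$$\Phi-\phi(v)\le C\bigl(N+\Phi-\phi(x)\bigr)\quad\text{for every vertex $v$ of $W_{j,t}$ above }Z.\tag{6}$$

Suppose that $Z$ meets a component $Z_1$ of $V_{i,t}$. Then $p_j^{-1}(Z\cap Z_1)$ is a non-empty open and closed subset of the generic fibre of an open formal subscheme. It therefore contains a vertex. The image of this vertex is a point of $Z_1$, to which we can apply (6) again.

The components of the $V_{j,t}$ form a closed covering of the connected space $X_t$, and their number is at most $\sum_j\deg\pi_j$. Start from a point with $\phi(x)\ge\Phi-1$. After a bounded number of applications of (6), we have $\Phi-\phi(v)\le CN$ for every $j$ and every vertex $v$ above $V_j$. By (5) and (P3), the reduction of $\operatorname{div}(p_j^*\sigma)$ above $V_j$ has degree at most $CN$.

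*Step 5: return to the polydisc.* The rescaled map $\pi_jp_j$ is a proper morphism from the open formal subscheme above $V_j$ to the formal affine space. Reduction of cycles commutes with proper push-forward; this is the projection formula of [Gub, §4] for the divisor of a scalar. The push-forward of $\operatorname{div}(p_j^*\sigma)$ is at least $\pi_{j*}\operatorname{div}\sigma$.

On special fibres the morphism is independent of $t$. It is given on finitely many open sets by forms of bounded degree. By Bézout's theorem, it multiplies the degrees of effective cycles by at most a constant. Thus $\delta_j(\operatorname{div}\sigma)\le CN$. ∎

## 5. Passage to the limit

**5.1. Proposition.** *Let $t_m\in\Omega(K_m)$ be geometric points whose underlying points tend to $\xi$. Suppose that each $X_{t_m}$ has a frame whose line bundle $L_m$ admits a fixed type $\tau$. Then $X_\xi$ is Moishezon.*

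*Proof.* Fix a non-principal ultrafilter on the integers. Let $K^*$ be the ring of bounded sequences in $\prod K_m$, modulo those that tend to zero along the ultrafilter. It is a complete algebraically closed extension of $k$. The $t_m$ define a point $t^*\in S(K^*)$ over $\xi$. In the same way, a sequence of points $x_m\in X_{t_m}$ has a limit in $X^*=X_{t^*}$. We show that $X^*$ is Moishezon.

*Limits of functions.* The algebra $\mathcal O(V_j)$ is finite projective over $\mathcal T=\mathcal O(\mathbb B^n_S(r))$. Choose elements $e_\nu$ and linear forms $e_\nu^\vee$ such that $u=\sum e_\nu^\vee(u)e_\nu$ for all $u$. Since $\pi_j$ is generically étale over $\xi$, there are $\gamma\in\mathcal T$, non-zero over $\xi$, and elements $e'_\nu$ such that
$$\gamma\, e_\nu^\vee(u)=\operatorname{Tr}(e'_\nu u).$$
The trace does not increase supremum norms. The Gauss norm is multiplicative, and that of $\gamma$ over $t_m$ tends to a positive limit. Hence, if $u_m\in\mathcal O(V_{j,t_m})$ is a bounded sequence, the power series $e^\vee_\nu(u_m)$ are bounded.

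Their coefficientwise limits define a function $u^*$ on the open set $V_j^\circ=\{|\pi_j|<r\}\subset X^*$. If $x_m$ has limit $x^*\in V_j^\circ$, then $u^*(x^*)=\lim u_m(x_m)$. Every $K^*$-point of $V_j^\circ$ is such a limit, by continuity of roots for the finite flat map $\pi_j$. Thus $u\mapsto u^*$ is compatible with sums, products, norms along $\pi_j$, and identities on overlaps.

*Limits of meromorphic functions.* Let $D_m$ be the divisor of a non-zero section of $L_m$. Let $F_{j,m}$ be an equation of $\pi_{j*}D_m$ on $\mathbb B^n(r)$ with Gauss norm $1$. By Theorem 4.1 its norm is attained on a monomial of bounded degree, so $F_j^*\ne0$. The pull-back of $F_{j,m}$ to $V_{j,t_m}$ has divisor at least $D_m$.

Fix $N$. Regard $E_m=H^0(X_{t_m},\mathcal O(ND_m))$ as a space of meromorphic functions, with the norm
$$\|\varphi\|=\max_j\ \sup_{V_{j,t_m}}|\varphi F_{j,m}^N|.$$
For a bounded sequence $\varphi_m\in E_m$, the quotients $(\varphi F_j^N)^*/(F_j^*)^N$ glue to a meromorphic function $\varphi^*$ on $X^*$.

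We claim that $\varphi^*\ne0$ if $\|\varphi_m\|=1$ for all $m$. The norm is attained at a Shilov point $y_m$ of some $V_{j,t_m}$, and $y_m$ lies in some $V'_i$. We may assume that $i$ and $j$ do not depend on $m$. Since $|F_{j,m}(y_m)|=1$, we have $|\varphi_m(y_m)|=1$. The limit $y^*$ lies, through $\pi_j$, over the Gauss point of $\mathbb B^n_{K^*}(r)$. It is therefore an Abhyankar point, and $F_i^*(y^*)\neq0$. Hence
$$|(\varphi F_i^N)^*(y^*)|=|F_i^*(y^*)|^N>0,$$
which proves the claim.

By (1), we can choose in each $E_m$ a $\tfrac12$-orthonormal family of $\binom{N+n}{n}$ elements. By the claim, their limits span a $K^*$-vector space $E^*$ of that dimension.

*Algebraic independence.* Fix $j$ and a point $x\in V_j^\circ(K^*)$ at which $\pi_j$ is étale. Let $0\ne\varphi^*\in E^*$, and put $u_m=\varphi_mF_{j,m}^N$. Apply Theorem 4.1 to $D_m$ and to $\operatorname{div}\varphi_m+ND_m$. It shows that the norm $\operatorname{Nm}_{\pi_j}(u_m)$ attains its Gauss norm on a monomial of degree at most $CN$, with $C$ independent of $N$.

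The same is true of the non-zero limit $\operatorname{Nm}_{\pi_j}(u^*)$, and of its expansion at $\pi_j(x)$. Since $u^*$ divides its norm, it vanishes at $x$ to order at most $CN$.

Order the monomials in local coordinates at $x$ by degree, and then lexicographically. The non-zero elements of $(F_j^*)^NE^*$ have exactly $\binom{N+n}{n}$ distinct lowest exponents. These all lie in $[0,CN]^n$. An affine hyperplane contains at most $(CN+1)^{n-1}$ integral points of this cube. For large $N$, the exponents therefore span $\mathbb R^n$ affinely.

So there are $n$ quotients of elements of $E^*$ whose values, for the valuation given by the lowest exponent, are linearly independent. These quotients are algebraically independent over $K^*$. ∎

**5.2. Theorem.** *Let $S$ be a smooth connected curve. If the fibre at one point of type 2 is Moishezon, then all fibres are Moishezon. If it is projective, then all fibres at points of type 2 are projective.*

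*Proof.* Let $\eta$ be the given point, and join it to another point $s$ by an arc. The interior points of the arc are of type 2. Suppose that the fibres over $[\eta,\xi)$ are Moishezon, for some $\xi\in(\eta,s]$. We show that $X_\xi$ is Moishezon.

Let $\zeta$ be $\xi$ if $\xi$ is rigid, and otherwise the branch at $\xi$ that points back along the arc. Localize at $\zeta$ and choose an atlas. On the localized curve there is still a half-open arc $J\subset\Omega$ of type 2 points, tending to $\xi$, over which the fibres are Moishezon.

Choose a mobile frame over a point of $J$, and a type $\tau$ admitted by its line bundle. Let $J_\tau$ be the set of points of $J$ over which some geometric fibre has a mobile frame admitting $\tau$.

Take any point of $J$ and a branch at that point along $J$. Proposition 2.3 and Remark 2.4(b) give a space $H\to\Omega$ with a family of frames, whose image contains a closed initial segment of this branch. Each point of the segment is the image of an Abhyankar point of $H$. By Propositions 2.5 and 3.9, if one point of the segment lies in $J_\tau$, then all do. Thus $J_\tau$ is open and closed in $J$, so $J_\tau=J$. Proposition 5.1 shows that $X_\xi$ is Moishezon.

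Remark 2.4(b) also shows that the Moishezon property extends from a point of type 2 along an initial segment of every branch. Hence it holds on all of $[\eta,s]$.

Now that all fibres are Moishezon, any arc between two points of type 2 is covered by finitely many segments as above. The last assertion of Proposition 2.5 propagates projectivity along them. ∎

## 6. Application to arbitrary bases

We return to the field $k$ of 1.3.

*Proof of Theorem 1.* After an extension of the ground field, each irreducible component of $S$ maps onto the original space, and contains an Abhyankar point over each of its Abhyankar points. By Remark 2.4(a), we may therefore enlarge $k$. In particular, normalization and Theorem 5.2 prove Theorem 1 for irreducible curves over any complete extension of $k$.

Assume now that $k$ is algebraically closed and that $S$ is reduced, of dimension $d$. Call two Abhyankar points *equivalent* if their fibres are simultaneously Moishezon and simultaneously projective.

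*Step 1.* Suppose that $S$ is an irreducible affinoid space, and choose a finite surjection $S\to\mathbb B^d$. Let $s_0\in S$. We define $s_1,\dots,s_d$ inductively. Let $S\to\mathbb B^{d-1}$ be the map that omits the $i$-th coordinate, and let $C_i$ be an irreducible component through $s_{i-1}$ of a fibre of this map. It is a curve, finite and surjective over a disc. Choose $s_i\in C_i$ above the Gauss point of this disc.

The point $s_d$ lies above the Gauss point of $\mathbb B^d$, so it is in the Shilov boundary of $S$. The case of curves shows that $X_{s_0}$ is Moishezon if $X_{s_d}$ is. If $s_0$ is an Abhyankar point of $S$, then so are all the $s_i$, and $s_{i-1},s_i$ are Abhyankar points of $C_i$. In that case $s_0$ is equivalent to $s_d$.

*Step 2.* Suppose that $S$ has a connected strictly semistable affine model. Near the generic point of a stratum of codimension one, the model is étale over $\{xy=q\}\times\widehat{\mathbb A}^{d-1}$. The fibre over the Gauss point of $\mathbb B^{d-1}$ is a smooth curve that contains the corresponding edge. The two ends of the edge are therefore equivalent. So all vertices are equivalent, and by Step 1 all Abhyankar points are equivalent.

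*Step 3.* In general, the smooth locus of $S$ is connected and contains all Abhyankar points. By (A3), each of its points has a neighbourhood covered by finitely many étale images of spaces as in Step 2. Two such images that meet share an Abhyankar point, because the fibre product is non-empty and étale over $S$. Hence all Abhyankar points of $S$ are equivalent. This proves (2).

For (1), take any $s_0\in S$. Apply Step 1 to an irreducible component through $s_0$ of an affinoid domain containing it. The resulting point $s_d$ is an Abhyankar point of $S$, so $X_{s_0}$ is Moishezon. ∎

*Proof of Theorem 2.* Suppose that some fibre is not Moishezon. By Theorem 1, no Abhyankar fibre is Moishezon. Enlarge $k$ as in 1.4.1, normalize $S$, and cover it by finitely many affinoid domains. Applying Theorem 5.2 to each component, we see that only rigid points can have Moishezon fibres. We may assume that $S$ is affinoid.

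In the proof of Proposition 2.3, the Hilbert space of $\mathfrak X/\varpi$ is the base change of one defined over a finitely generated ring. It is therefore covered by countably many affine étale charts. So every divisor on a fibre over a rigid point occurs in one of countably many families over affinoid spaces $\mathfrak H_\eta$.

By noetherian induction, each $\mathfrak H_\eta$ is a finite union of irreducible Zariski locally closed subsets on which the following condition is constant: the subspace is a divisor whose complete linear system is a frame. A subset on which the condition holds has no point of type 2 in its image in $S$. Its image is therefore a single rigid point. This proves countability.

The last assertion follows because a disc has uncountably many rigid points. ∎

## 7. Algebraization problems

*Proof of Theorem 3(1).* The image of $\mathcal M(\mathcal B)$ is a non-empty analytic domain [Duc, Theorem 9.2.1], so it contains an Abhyankar point. A geometric fibre above this point is the analytification of a scheme, hence Moishezon. Theorem 1 applies. ∎

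The example for the second part comes from monodromy. It is a non-archimedean version of the complex fibre bundles with infinite monodromy described in [Kol, §3].

*Proof of Theorem 3(2).* Let
$$\mathcal A=k\langle x,y\rangle/\bigl(xy(1-x-y)-\varpi\bigr).$$
The curve $S=\mathcal M(\mathcal A)$ is smooth, and its reduction is a triangle of lines. So $|S|$ retracts onto a circle. Let $\widetilde S\to S$ be the universal topological covering, with group $\mathbb Z$.

Let $E$ be an elliptic curve over $k$. Put $Y=E\times E$ and $g(u,w)=(u+w,w)$. Define
$$X=(\widetilde S\times Y^{\rm an})/\mathbb Z,$$
where the generator acts on $Y$ by $g$. This is a locally trivial bundle over $S$, so it is smooth and proper. Choose a finite covering of $S$ by affinoid domains over which it is trivial, and let $\mathcal M(\mathcal B)$ be their disjoint union. Then $\mathcal M(\mathcal B)\to S$ is faithfully flat, and $X_{\mathcal B}\simeq Y_{\mathcal B}^{\rm an}$ is projective.

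Suppose that $X=\mathcal X^{\rm an}$ for a scheme $\mathcal X$ locally of finite type over $\mathcal A$. We may assume that $k$ is algebraically closed. The scheme $\mathcal X$ is irreducible and smooth of relative dimension two. Relative étale coordinates on a non-empty open subscheme give two meromorphic functions on $X$. Let $L$ be the line bundle of their common polar divisor. It carries a frame on some fibre.

For a curve $\Gamma\subset Y$, let $d(\Gamma)$ be the degree of the pull-back of $L$ to $\{\tilde s\}\times\Gamma$. Since $\widetilde S$ is connected, this does not depend on $\tilde s$. Hence $d(g\Gamma)=d(\Gamma)$. The frame is non-constant on a general translate of $E\times\{0\}$, so $d(E\times\{0\})>0$.

Put $\Gamma_m=g^m(\{0\}\times E)=\{(mw,w):w\in E\}$. By the theorem of the cube, $d(\Gamma_m)$ is a quadratic polynomial in $m$ with leading coefficient $d(E\times\{0\})$. But $d(\Gamma_m)$ is independent of $m$, a contradiction. ∎
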